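\documentclass[final,1p,times]{elsarticle}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{conv}[prop]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{frontmatter}

\title{Asymptotic existence of group-invariant Hadamard matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hadamard matrix that is invariant under a cyclic group has order $1$ or $4$. We show that this rigidity disappears when the group is multiplied by an abelian $2$-group. For an arbitrary finite group $G$, we prove that a $(G\times T)$-invariant Hadamard matrix exists for some abelian $2$-group $T$ if and only if the odd part of $|G|$ is a square. In particular, for every odd $u$ and all large $t$ there is an abelian Hadamard difference set, or perfect binary array, in a group of order $4^tu^2$. The odd part of this group can be prescribed, and it can be cyclic. In the abelian examples known so far, every prime $p\geq5$ divides $u$ to an even power. The main tool is an operation that adds the columns of perfect arrays in arbitrarily chosen groups and keeps the autocorrelation perfect.
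\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $\mathcal G$ be a finite group of order $n$. A matrix $C$ with rows and columns indexed by $\mathcal G$ is \emph{$\mathcal G$-invariant} if $C_{x,y}=c(x^{-1}y)$ for some function $c$ on $\mathcal G$, called its \emph{generator}. For cyclic $\mathcal G$ these are the circulant matrices. We consider the conditions
\begin{equation}\label{Conditions}
\left\{
\begin{array}{l}
\text{$C$ is a $\mathcal G$-invariant matrix with generator $c$}\,; \\
c(x)\in\{1,-1\} \quad\text{for all}\; x\in\mathcal G\,; \\
CC^\top=nI\,.
\end{array}
\right.
\end{equation}
For $n>1$ they force $n=4M^2$ with an integer $M$. The solutions are also studied under two other names:
\begin{itemize}
\item \emph{Hadamard difference sets}: the elements at which $c$ takes its less frequent value form a difference set with parameters $(4M^2,2M^2-M,M^2-M)$;
\item \emph{perfect binary arrays}: for $\mathcal G=\Z_{s_1}\times\cdots\times\Z_{s_k}$, the generator is an $s_1\times\cdots\times s_k$ array of signs whose nontrivial periodic autocorrelations all vanish.
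\end{itemize}
The basic problem is to decide which orders and which groups occur; see the survey~\cite{DJ96} and \cite[Chapter~VI]{BJL}.

The cyclic case is the subject of the circulant Hadamard conjecture~\cite{Ry}, which allows only $n=1$ and $n=4$. Following partial results of Turyn~\cite{Tu65}, Schmidt~\cite{Sch} and others, a proof has been given in the recent preprint~\cite{OAI}. Looking for further sequences with perfect autocorrelation, Turek and Goyeneche~\cite{TG} kept the group cyclic and let the diagonal entry be any $d\geq0$. They found only solutions with $n=2d+2$, and conjectured that there are no others. We relax the circulant problem in the opposite way. All entries remain $\pm1$, but the group may be multiplied by an abelian $2$-group. A circulant matrix then becomes a block circulant matrix with commuting blocks whose size is a power of two.

Noncyclic groups admit many solutions, but the known values of $M$ are very special. Abelian $2$-groups were settled by Kraemer~\cite{Kr}. Powers of $3$ were obtained by Turyn~\cite{Tu84} and, in further groups, by Arasu et al.~\cite{ADJS}. Xia~\cite{Xi} constructed examples with $M=p^2$ for primes $p\equiv3\pmod4$, and Chen~\cite{Ch}, building on work of Wilson and Xiang~\cite{WX}, did so for all odd primes. With product constructions, this gives abelian solutions for
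\begin{equation}\label{known}
M=2^a3^bw^2\,.
\end{equation}
Two theorems of McFarland suggest that \eqref{known} might be necessary. There is no abelian solution with $M$ a prime $p\geq5$~\cite{MF89}, and every symmetric abelian solution satisfies~\eqref{known}~\cite{MF90}. Smith~\cite{Sm} found a nonabelian solution with $M=5$. As far as we know, no abelian solution outside~\eqref{known} has been found, and no solution in any group with a prime $p\geq7$ dividing $M$ to an odd power. The new abelian difference sets of~\cite{Mult1,Mult2} do not have Hadamard parameters.

Much more is known under weaker requirements. Seberry~\cite{Se} proved that Hadamard matrices of order $2^tu$ exist for every odd $u$ and all large $t$, and de Launey and Smith~\cite{LS} proved the same for cocyclic Hadamard matrices. Every abelian group has an invariant complex Hadamard matrix whose entries are roots of unity of an order depending on the group~\cite{DS}.

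Our main result, Theorem~\ref{Thm: main}, is the corresponding statement for~\eqref{Conditions}, with the group prescribed up to a $2$-group:
\begin{quote}
\emph{Let $G$ be any finite group. Conditions~\eqref{Conditions} have a solution for $\mathcal G=G\times T$, with some abelian $2$-group $T$, if and only if the odd part of $|G|$ is a square.}
\end{quote}
Thus every odd number is the odd part of $M$ for some abelian solution. The group $G$ may be cyclic of any of the orders $4u^2$ that the circulant Hadamard conjecture excludes. The proof is constructive, but the group $T$ it produces is extremely large. It does not address the conjecture of~\cite{TG} for odd $d\geq3$.

The construction starts from solutions with integer entries. We build these from Legendre symbols and from Eisenstein sums, which are eigenvalues of the negacyclic conference matrices of Delsarte, Goethals and Seidel~\cite{DGS}. The difficulty is to make the entries equal to $\pm1$. For this we use the interleaving of arrays by characters of an elementary abelian $2$-group. That idea goes back to McFarland~\cite{MF73} and underlies the building sets of Davis and Jedwab~\cite{DJ97}. The new step is to interleave many affine copies of the arrays, placed so that their columns are added in any groups we choose. This lets us run a binary Euclidean algorithm on the entries. The use of many extra dimensions to gain room is reminiscent of the tiling theorem of Gruslys, Leader and Tan~\cite{GLT}, although we do not need that theorem.

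Section~\ref{Preliminaries} introduces perfect arrays and three elementary operations on them. Section~\ref{Section: regrouping} shows how to regroup columns and reduce their entries. In Section~\ref{Section: integer} we construct the integer solutions. Section~\ref{Section: signs} contains the main theorem and its consequences.

\section{Preliminaries}\label{Preliminaries}

\begin{conv}\label{Setting}
Throughout, $G$ is a finite group, written multiplicatively, and $E=2^\kappa\geq2$ is a fixed power of two. An \emph{auxiliary group} is a finite abelian group of exponent dividing $E$, written additively. A subset of $G$ is identified with the sum of its elements in $\Z[G]$. For $v=\sum_g v_g\,g\in\mathbb C[G]$ we put $v^*=\sum_g\overline{v_g}\,g^{-1}$.
\end{conv}

Let $T$ be an auxiliary group. An integer-valued function on $G\times T$ can be viewed as a map $X\colon T\to\Z[G]$. We call $X$ an \emph{array over $T$}, and we call the elements $X(t)$ its \emph{columns}. For a character $\tau$ of $T$ let
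$$
\widehat X(\tau)=\sum_{t\in T}\tau(t)X(t)\in\mathbb C[G]\,.
$$
The array is \emph{perfect with norm $\rho>0$} if
\begin{equation}\label{perfect}
\widehat X(\tau)\,\widehat X(\tau)^*=\rho\qquad\text{for every character $\tau$ of $T$.}
\end{equation}
By Fourier inversion on $T$, this says that $XX^*=\rho$ in $\Z[G\times T]$. Equivalently, the matrix $C$ with generator $X$ satisfies $CC^\top=\rho I$. So the solutions of~\eqref{Conditions} for $\mathcal G=G\times T$ are the perfect arrays with all entries $\pm1$.

A map between auxiliary groups is \emph{affine} if it is a homomorphism followed by a translation. We write $\langle\cdot,\cdot\rangle$ for the standard bilinear form on $\F_2^k$.

\begin{prop}\label{Prop.basic}
Let $X$ be a perfect array over $T$ with norm $\rho$.
\begin{itemize}
\item[(i)] For every $g\in G$, the arrays $\pm gX$ are perfect with norm $\rho$.
\item[(ii)] Let $\phi\colon T\to T'$ be an injective affine map. The array over $T'$ with column $X(t)$ at $\phi(t)$, and zero columns elsewhere, is perfect with norm $\rho$. We call it the image of $X$ under $\phi$.
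\item[(iii)] Let $U=\F_2^k$, and let $X_\alpha$, $\alpha\in U$, be perfect arrays over $T$ with norm $\rho$. Then
$$
F(t,y)=\sum_{\alpha\in U}(-1)^{\langle\alpha,y\rangle}X_\alpha(t)
$$
is a perfect array over $T\times U$ with norm $|U|^2\rho$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is immediate from~\eqref{perfect}. In (ii), write $\phi(t)=\lambda(t)+t_0$ with a homomorphism $\lambda$. The transform of the image at $\tau$ is $\tau(t_0)\widehat X(\tau\circ\lambda)$. In (iii), the transform of $F$ at the character $(t,y)\mapsto\tau(t)(-1)^{\langle\alpha,y\rangle}$ is $|U|\widehat X_\alpha(\tau)$.
\end{proof}

The \emph{energy} of an array $X$ is
$$
\en(X)=\sum_{g\in G}\Bigl(\sum_{t\in T}X(t)_g^2\Bigr)g\in\Z[G]\,.
$$
If $X$ is perfect, the coefficients of $\en(X)$ add up to its norm.

A \emph{family} is a list of perfect arrays with a common norm, whose length is a power of two (possibly $1$). Repetitions are allowed. The columns of a family are the columns of all its members, counted with multiplicity, and its energy is the sum of their energies.

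Two simple facts will be used repeatedly. First, every auxiliary group embeds in $\Z_E^r$ for large $r$. By Proposition~\ref{Prop.basic}(ii), we may therefore assume that all members of a family are arrays over the same group $T=\Z_E^r$; this only adds zero columns. Second, repeating a family $2^j$ times gives a family over the same $T$.

\section{Regrouping the columns of perfect arrays}\label{Section: regrouping}

We first construct a system of affine maps with one parameter $\nu_s$ for every point $s\in T$. The value of a map at $t$ is independent of $\nu_t$ and determines all the other parameters.

\begin{lem}\label{Lemma maps}
Let $T=\Z_E^r$ and $V=\F_2^m$, where $2^m>|T|$. There are a group $H$ that is a direct power of $\Z_E$, a set $D$ whose size is a power of two, and affine maps
$$
\phi_{\nu,d}\colon T\to H\,,\qquad \nu=(\nu_s)_{s\in T}\in V^T,\quad d\in D\,,
$$
with the following properties for every $t\in T$:
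\begin{itemize}
\item[(i)] $\phi_{\nu,d}(t)$ does not depend on $\nu_t$;
\item[(ii)] the map $\bigl((\nu_s)_{s\neq t},d\bigr)\mapsto\phi_{\nu,d}(t)$ is a bijection from $V^{T\setminus\{t\}}\times D$ onto $H$.
\end{itemize}
\end{lem}

\begin{proof}
Let $H=\bigoplus_{s\in T}T^m$, and let $\iota_s\colon T^m\to H$ be the inclusion of the summand indexed by $s$. For $z\in V$ and $x\in T$ put $z\star x=(z_1x,\ldots,z_mx)\in T^m$, where the coordinates of $z$ are read as the integers $0$ and $1$. The map
$$
\sigma_\nu(t)=\sum_{s\in T}\iota_s\bigl(\nu_s\star(t-s)\bigr)
$$
is affine in $t$, and its value at $t$ does not depend on $\nu_t$. The maps $\phi_{\nu,d}$ will be translates of $\sigma_\nu$.

For $0\leq j<\kappa$ let $T_j=2^jT/2^{j+1}T$ and
$$
H_j=2^jH/2^{j+1}H=\bigoplus_{s\in T}V\otimes_{\F_2}T_j\,.
$$
Choose a multiplication that makes $V$ a field. Then $H_j$ is a vector space over $V$. If $x\in2^jT\setminus2^{j+1}T$ has class $\bar x$ in $T_j$, then $z\star x$ has class $z\otimes\bar x$. As $z$ runs through $V$, this class runs exactly once through a one-dimensional $V$-subspace.

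Fix $t$, and write $\sigma_\nu(t)=\sigma_0+\cdots+\sigma_{\kappa-1}$, where $\sigma_j\in2^jH$ collects the terms with $t-s\in2^jT\setminus2^{j+1}T$. Each parameter $\nu_s$ with $s\neq t$ occurs in exactly one $\sigma_j$. As the parameters occurring in $\sigma_j$ vary, the class of $\sigma_j$ runs exactly once through a $V$-subspace $W_{t,j}$ of $H_j$. The dimension of this subspace is $|2^jT|-|2^{j+1}T|$, which does not depend on $t$.

For fixed $j$, the subspaces $W_{t,j}$, $t\in T$, have a common complement. Indeed, if they are proper, their union has at most $|T|\,|H_j|/|V|<|H_j|$ elements. So we can choose a vector outside all of them, adjoin it to each, and repeat until they equal $H_j$. The chosen vectors span a common complement. Let $D_j\subseteq2^jH$ contain one representative of each element of this complement. Put
$$
D=D_0\times\cdots\times D_{\kappa-1}\,,\qquad \phi_{\nu,d}(t)=\sigma_\nu(t)+d_0+\cdots+d_{\kappa-1}\,.
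$$
Then $|D|$ is a power of two and (i) holds.

For (ii), let $h\in H$ and consider the equation $h=\sum_j(\sigma_j+d_j)$. Modulo $2H$, it has exactly one solution for $d_0$ and the parameters in $\sigma_0$. With these fixed, it has modulo $4H$ exactly one solution for $d_1$ and the parameters in $\sigma_1$. Continuing until $2^\kappa H=0$, we find exactly one solution in all.
\end{proof}

The next proposition is the main step of the paper. The partition in it is arbitrary and need not respect the structure of $T$.

\begin{prop}\label{Prop.regroup}
Let $X_1,\ldots,X_k$ be a family over $T=\Z_E^r$, and let $N>|T|$ be a power of two. Divide the $k|T|$ columns of the family into $N$ classes, some of which may be empty. Then there are a perfect array $F$ over a group $T'\cong\Z_E^a\times\Z_2^b$ and a partition of $T'$ into $N$ parts of equal size, one for each class, such that:
\begin{itemize}
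\item[(i)] on the part belonging to a class with columns $v_1,\ldots,v_\ell$, every column of $F$ has the form $\pm v_1\pm\cdots\pm v_\ell$;
\item[(ii)] if $\ell=2$, then the columns of $F$ are $\pm(v_1+v_2)$ on one half of this part and $\pm(v_1-v_2)$ on the other half.
\end{itemize}
\end{prop}

\begin{proof}
Let $N=2^m$. Label the classes by the elements of $V=\F_2^m$, and take $H$, $D$ and $\phi_{\nu,d}$ from Lemma~\ref{Lemma maps}.

Let $A=\{1,\ldots,k\}\times T$. For $\alpha=(i,x)\in A$ let $Y_\alpha$ be the translate $Y_\alpha(t)=X_i(t+x)$, and let $w(\alpha,t)\in V$ be the label of the class containing the column of $X_i$ at $t+x$. For each fixed $t$, the list $\bigl(Y_\alpha(t)\bigr)_{\alpha\in A}$ contains every column of the family exactly once.

The sizes of $A$ and $D$ are powers of two. Identify each of these sets, in any way, with a coordinate space over $\F_2$, and put $U=A\times V^T\times D$. For $(\alpha,\nu,d)\in U$, take the image of $Y_\alpha$ under the injective affine map
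$$
T\to T\times H\,,\qquad t\mapsto\bigl(t,\phi_{\nu,d}(t)\bigr)\,,
$$
and multiply it by the sign $(-1)^{\sum_{s\in T}\langle\nu_s,w(\alpha,s)\rangle}$. By Proposition~\ref{Prop.basic}(i) and (ii), these $|U|$ arrays are perfect with a common norm. Proposition~\ref{Prop.basic}(iii) combines them into a perfect array $F'$ over $T'=T\times H\times U$.

We compute the column of $F'$ at a point $(t,h,y,z,y')$, where $(y,z,y')\in A\times V^T\times D$. Only the triples $(\alpha,\nu,d)$ with $\phi_{\nu,d}(t)=h$ contribute. By Lemma~\ref{Lemma maps}, this equation determines $d$ and all $\nu_s$ with $s\neq t$, and it leaves $\nu_t$ free. Hence
\begin{align*}
F'(t,h,y,z,y')
&=\sum_{\alpha\in A}\;\sum_{\nu_t\in V}(-1)^{\langle\alpha,y\rangle+\langle d,y'\rangle+\sum_{s\in T}\langle\nu_s,\,z_s+w(\alpha,s)\rangle}\,Y_\alpha(t)\\
&=N\sum_{\substack{\alpha\in A\\ w(\alpha,t)=z_t}}(-1)^{\langle\alpha,y\rangle+\langle d,y'\rangle+\sum_{s\neq t}\langle\nu_s,\,z_s+w(\alpha,s)\rangle}\,Y_\alpha(t)\,.
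\end{align*}
The last sum is a signed sum of the columns in the class labelled $z_t$. So $F=F'/N$ is a perfect array, and (i) holds when $T'$ is partitioned according to the value of $z_t$. Each part has $|T'|/N$ elements.

Suppose that the sum has two terms, with indices $\alpha\neq\alpha'$. The product of their signs is $(-1)^{\langle\alpha+\alpha',y\rangle}$ times a factor independent of $y$. As $y$ runs through $A$, this product takes the values $1$ and $-1$ equally often. This proves (ii).
\end{proof}

From now on it suffices to know how often each column occurs. The \emph{column count} of a family assigns to each pair $\pm v$, where $0\neq v\in\Z[G]$, the number of columns equal to $v$ or $-v$. A function $\mu$ on such pairs is \emph{admissible} if $2^j\mu$ is the column count of a family for some $j\in\Z$. By repeating the family, we can then take $j$ as large as we like. The values of $\mu$ lie in $\Z[\frac12]$, and we call them \emph{weights}. Let $\delta_v$ be the function equal to $1$ at $\pm v$ and $0$ elsewhere, and let $\delta_0=0$.

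\begin{corol}\label{Coro.move}
Let $\mu$ be admissible, let $v,w\in\Z[G]$ be nonzero, and let $\varepsilon\in\Z[\frac12]$ be positive with $\varepsilon(\delta_v+\delta_w)\leq\mu$. Then
\begin{equation}\label{move}
\mu'=\mu-\varepsilon(\delta_v+\delta_w)+\frac{\varepsilon}{2}(\delta_{v+w}+\delta_{v-w})
\end{equation}
is admissible.
\end{corol}

\begin{proof}
Take a family over $T=\Z_E^r$ with column count $2^j\mu$, where $2^j\varepsilon$ is an integer. Form $2^j\varepsilon$ classes, each consisting of one column $\pm v$ and one column $\pm w$. Put every other column in a class of its own. Add empty classes until the number $N$ of classes is a power of two larger than $|T|$. The array given by Proposition~\ref{Prop.regroup} has column count $2^j\frac{|T'|}{N}\mu'$, and $|T'|/N$ is a power of two.
\end{proof}

We refer to \eqref{move} as \emph{pairing} weight $\varepsilon$ of $v$ with $w$. The case $w=v$, $\varepsilon=\mu(v)/2$ removes all the weight from $v$ and adds one quarter of it at $2v$. We call this \emph{doubling} $v$.

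A nonzero element of $\Z[G]$ is \emph{ternary} if its coefficients lie in $\{0,1,-1\}$. Ternary elements are always counted up to sign. A family with column count $\mu$ is \emph{primitive} if
\begin{itemize}
\item every nonzero column is an integer multiple of a ternary element, and
\item for each ternary $v$, the set of positive integers $a$ with $\mu(av)>0$ is empty or has no common odd prime divisor.
\end{itemize}
The \emph{mass} of $v$ in such a family is $m(v)=\sum_{a\geq1}a^2\mu(av)$. The energy of the family is then
\begin{equation}\label{energy mass}
\sum_{v\ \mathrm{ternary}}m(v)\supp(v)\,.
\end{equation}

\begin{prop}\label{Prop.Euclid}
Suppose that a primitive family has masses $m(v)$. Then there are an integer $j$ and a family whose nonzero columns are all ternary, such that each ternary $v$ occurs, up to sign, exactly $2^jm(v)$ times.
\end{prop}

\begin{proof}
Let $\mu$ be the column count of the given family, and fix a ternary $v$ with $m(v)>0$. We apply Corollary~\ref{Coro.move} only to multiples of $v$, so all other weights stay unchanged. Call the positive integers $a$ with $\mu(av)>0$ the \emph{values}. Pairing $av$ with $bv$ preserves the mass, because
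$$
a^2+b^2=\tfrac12(a+b)^2+\tfrac12(a-b)^2\,.
$$
It also preserves the absence of a common odd prime divisor of the values, because an odd prime dividing $a+b$ and $a-b$ divides $a$ and $b$.

By doubling, we can give all values the same $2$-adic valuation, namely the largest one present. Call this \emph{levelling}. It does not change the set of odd parts of the values. Suppose that more than one value is left after levelling. Let $a$ be the largest value, let $\alpha$ be its weight, and let $\beta>0$ be the total weight of the other values. For any other value $b$, the numbers $a+b$ and $a-b$ lie strictly between $0$ and $2a$ and have larger $2$-adic valuation than $a$. Their odd parts are therefore smaller than that of $a$. There are two cases.
\begin{itemize}
\item If $\beta\geq\alpha$, pair all the weight of $a$ with weight of the other values. Then $a$ disappears, and the largest odd part of a value decreases.
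\item If $\beta<\alpha$, pair all the weight of the other values with weight of $a$. Now $a$ has weight $\alpha-\beta$. The new values have total weight $\beta$, and all have larger valuation than $a$. Level again. If $a$ is doubled $i$ times, then every other value is doubled at most $i-1$ times. The largest odd part is unchanged, and the ratio $\beta/\alpha$ is multiplied by at least $4$.
\end{itemize}
The second case cannot occur infinitely often in succession, and the first case can occur only finitely often. So we reach a single value. It has no odd prime divisor, so it is a power of two.

Do this for every $v$ with $m(v)>0$, and then double until the remaining value is the same number $2^\ell$ for all $v$. The resulting function $\sum_v4^{-\ell}m(v)\,\delta_{2^\ell v}$ is admissible. Take a family whose column count is this function times a power of two, and divide all its members by $2^\ell$.
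\end{proof}

\section{Integer solutions with uniform energy}\label{Section: integer}

A solution of~\eqref{Conditions} for $G\times T$ has energy $|T|\cdot G$. The operations in Corollary~\ref{Coro.move} and Proposition~\ref{Prop.Euclid} multiply the energy by a power of two. We therefore need a primitive family whose energy is already $G$ times a power of two. Taking all $G$-translates of one array does not achieve this, since the length of a family must be a power of two.

In this section we assume that
\begin{equation}\label{Assumption}
\text{the odd part of $|G|$ is a square $u^2$, and $E\nmid p+1$ for every prime $p\mid u$.}
\end{equation}
Let $\zeta=\mathrm e^{2\pi\mathrm i/E}$. The powers $\zeta^j$ with $0\leq j<E/2$ form a $\Z$-basis of $\Z[\zeta]$. The next lemma rests on the classical evaluation of the modulus of an Eisenstein sum, see~\cite[Chapter~12]{BEW}.

\begin{lem}\label{Lemma Gauss}
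For every positive divisor $q$ of $u^2$ there is a function $\gamma_q\colon\Z_E\to\Z$ such that:
\begin{itemize}
\item[(i)] for a character $\tau$ of $\Z_E$, the number $\bigl|\sum_j\tau(j)\gamma_q(j)\bigr|^2$ equals $4q$ if $\tau(E/2)=-1$, and equals $0$ otherwise;
\item[(ii)] $\sum_j\gamma_q(j)^2=2q$;
\item[(iii)] the values of $\gamma_q$ have no common prime divisor.
\end{itemize}
\end{lem}

\begin{proof}
Let $p\mid u$ be a prime, and let $2^s$ be the largest power of two dividing $p+1$. Then $2^{s+1}$ divides both $E$ and $p^2-1$. Take a character $\chi$ of $\F_{p^2}^\times$ of order $2^{s+1}$. It is nontrivial on $\F_p^\times$, which is the subgroup of $(p+1)$th powers. Let $\operatorname{Tr}$ be the trace to $\F_p$, and put
$$
\theta_p=\sum_{\operatorname{Tr}y=1}\chi(y)\in\Z[\zeta]\,.
$$
The nonzero elements of trace zero form a coset of $\F_p^\times$, so $\chi$ sums to zero over them. Sorting the other elements by their trace gives
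$$
\sum_{y\in\F_{p^2}^\times}\chi(y)\,\mathrm e^{2\pi\mathrm i\operatorname{Tr}(y)/p}=\theta_p\sum_{x\in\F_p^\times}\chi(x)\,\mathrm e^{2\pi\mathrm ix/p}\,.
$$
These two Gauss sums have moduli $p$ and $\sqrt p$. Hence $\theta_p\overline{\theta_p}=p$.

For $q=\prod_pp^{e_p}$ let $\theta=\prod_p\theta_p^{e_p}$, so that $\theta\overline\theta=q$. We claim that no prime number divides $\theta$ in $\Z[\zeta]$. Such a prime $p$ would divide $q$. The factors $\theta_{p'}$ with $p'\neq p$ are units modulo $p$, so $\theta_p$ would be nilpotent in $\Z[\zeta]/(p)=\F_p[x]/(x^{E/2}+1)$. This ring has no nonzero nilpotent elements, because $p$ is odd. Thus $p\mid\theta_p$, which contradicts $\theta_p\overline{\theta_p}=p$.

Write $\theta=\sum_{0\leq j<E/2}a_j\zeta^j$, and set $\gamma_q(j)=a_j$ and $\gamma_q(j+E/2)=-a_j$. The claim gives (iii). If $\tau(E/2)=1$, the sum in (i) vanishes. Otherwise $\tau(1)$ is a primitive $E$th root of unity, and the sum is twice a Galois conjugate of $\theta$. This proves (i), and (ii) follows from Parseval's identity.
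\end{proof}

Let $p\mid u$ be a prime, and let $P$ be a Sylow $p$-subgroup of $G$. By~\eqref{Assumption}, $|P|=p^{2f}$ for an integer $f$. Choose subgroups
$$
\{1\}=K_0<K_1<\cdots<K_f\,,\qquad |K_l|=p^l\,,
$$
all normal in $P$. For $1\leq l\leq f$, identify $K_l/K_{l-1}$ with $\Z_p$. Let $L_l\in\Z[K_l]$ be the element whose coefficient at $g$ is the Legendre symbol of the class of $g$. It is ternary with support $K_l\setminus K_{l-1}$, and its coefficients add up to zero.

The periodic autocorrelation of the Legendre symbol is $p-1$ at the zero shift and $-1$ at every other shift. In terms of the idempotents $\eta_l=p^{-l}K_l$, this gives
\begin{equation}\label{squares}
L_lL_l^*=p^{l-1}(pK_{l-1}-K_l)=p^{2l-1}(\eta_{l-1}-\eta_l)\,.
\end{equation}
For $l\leq i$ we have $L_lK_i=0$, and $L_i^*=\eta_{i-1}L_i^*$. Using also the normality of $K_i$ in $P$, we obtain for $x\in P$
\begin{equation}\label{cross}
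L_lL_i^*=0\quad(l<i)\,,\qquad L_l(xK_i)^*=0\quad(l\leq i)\,,\qquad (xK_i)(xK_i)^*=p^{2i}\eta_i\,.
\end{equation}

Let $\omega\colon\Z_E\to\Z$ be the indicator function of $\{0,E/2\}$. Take an elementary abelian $2$-group $B$ with distinct elements $b_{-1},b_0,\ldots,b_f$. For $0\leq i\leq f$ and $x\in P$, define an array $X_{i,x}$ over $\Z_E\times B$ by
\begin{equation}\label{seed}
\begin{aligned}
X_{i,x}(j,b_{-1})&=u\,\omega(j)\,x\,,\\
X_{i,x}(j,b_0)&=\gamma_{u^2/p^{2i}}(j)\,xK_i\,,\\
X_{i,x}(j,b_l)&=\gamma_{u^2/p^{2l-1}}(j)\,L_l\qquad(1\leq l\leq i)\,,
\end{aligned}
\end{equation}
with all other columns zero. The array $Z=X_{0,1}$ involves only $\omega$ and $\gamma_{u^2}$. Apart from zero columns it does not depend on $p$, and it is also defined when $u=1$.

\begin{prop}\label{Prop.seed}
The arrays $X_{i,x}$ and $Z$ are perfect with norm $4u^2$. Their energies are $\en(Z)=4u^2\cdot1_G$ and
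\begin{equation}\label{seed energy}
\en(X_{i,x})=2u^2x+\frac{2u^2}{p^{2f}}R_{i,x}\,,\quad\text{where}\quad
R_{i,x}=p^{2f-2i}xK_i+\sum_{l=1}^ip^{2f-2l+1}(K_l-K_{l-1})\,.
\end{equation}
\end{prop}

\begin{proof}
Let $\tau$ be a character of $\Z_E\times B$. If $\tau(E/2,0)=1$, only the first line of~\eqref{seed} contributes, and $\widehat X_{i,x}(\tau)=\pm2ux$. This satisfies~\eqref{perfect} with $\rho=4u^2$. Otherwise the first line contributes nothing, and Lemma~\ref{Lemma Gauss}(i) gives
$$
\widehat X_{i,x}(\tau)=c_0\,xK_i+\sum_{l=1}^ic_lL_l\,,\qquad |c_0|^2=\frac{4u^2}{p^{2i}}\,,\quad |c_l|^2=\frac{4u^2}{p^{2l-1}}\,.
$$
By \eqref{squares} and \eqref{cross},
$$
\widehat X_{i,x}(\tau)\widehat X_{i,x}(\tau)^*=4u^2\Bigl(\eta_i+\sum_{l=1}^i(\eta_{l-1}-\eta_l)\Bigr)=4u^2\,.
$$
The energies follow from Lemma~\ref{Lemma Gauss}(ii). The same computation with $i=0$ and $x=1$ covers $Z$.
\end{proof}

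\begin{prop}\label{Prop.uniform}
Under assumption~\eqref{Assumption}, there are a power of two $Q$ and a primitive family whose masses satisfy
\begin{equation}\label{uniform}
\sum_{v}m(v)\supp(v)=Q\cdot G
\qquad\text{and}\qquad
\sum_{|\supp(v)|\geq2}m(v)\leq Q\,.
\end{equation}
\end{prop}

\begin{proof}
We first make the energy uniform modulo $u^2$. For each prime $p\mid u$ we have
\begin{equation}\label{telescope}
\sum_{x\in P/K_f}R_{f,x}-\sum_{i=0}^{f-1}p^i\sum_{\substack{x\in K_{i+1}/K_i\\ x\notin K_i}}R_{i,x}=P\,,
\end{equation}
where $x$ runs through coset representatives. Indeed, the first terms of the $R_{i,x}$ contribute
$$
P-\sum_{l=1}^fp^{2f-l+1}(K_l-K_{l-1})
$$
to the left side. The term $p^{2f-2l+1}(K_l-K_{l-1})$ occurs with total coefficient
$$
p^f-\sum_{i=l}^{f-1}(p-1)p^i=p^l\,,
$$
so everything except $P$ cancels.

Let $\Lambda$ be the additive subgroup of $\Z[G]/u^2\Z[G]$ generated by the energies of all arrays $gX_{i,x}$, where $g\in G$ and $p$ runs through the primes dividing $u$. By \eqref{seed energy} and \eqref{telescope}, $\Lambda$ contains $2u^2p^{-2f}\,gP$ for every $g$. Summing over the left cosets of $P$, we see that it contains $2u^2p^{-2f}\,G$. The integer $2u^2p^{-2f}$ is not divisible by $p$. As $p$ varies, these integers therefore generate $\Z/u^2\Z$, and so $G\in\Lambda$.

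Since $\Lambda$ is finite, each of its elements is a sum of generators with nonnegative coefficients. Thus there is a finite list $\mathcal L$ of arrays $gX_{i,x}$ whose total energy $\sum_ge_g\,g$ satisfies
$$
e_g\equiv1\pmod{u^2}\qquad\text{for all }g\in G\,.
$$
For $u=1$ we take the empty list.

Choose $k$ with $2^k\equiv1\pmod{u^2}$ and $2^k>\sum_ge_g$. Form a list consisting of
\begin{itemize}
\item four copies of $\mathcal L$, and
\item $(2^k-e_g)/u^2$ copies of $gZ$ for each $g\in G$; this number is a positive integer.
\end{itemize}
All members are perfect with norm $4u^2$, and the total energy is $Q\cdot G$ with $Q=2^{k+2}$. Adding up the coefficients of the energy shows that the length of the list is $2^k|G|/u^2$. This is a power of two, so the list is a family.

Each nonzero column is a multiple of a ternary element $v$ of the form $g$, $gK_i$ or $gL_l$. For each $v$ that occurs, the family contains all the columns $\gamma_q(j)v$, $j\in\Z_E$, for some $q$. For $v=g$ these are supplied by $gZ$, and otherwise by the last two lines of~\eqref{seed}. By Lemma~\ref{Lemma Gauss}(iii), the family is primitive.

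The equality in~\eqref{uniform} now follows from~\eqref{energy mass}. Columns with at least two nonzero entries occur only in the copies of $\mathcal L$, so their total mass is at most $4\sum_ge_g<Q$.
\end{proof}

\begin{ex}
Let $G$ be cyclic of order $25$ and let $E=4$. The numbers $2+\mathrm i$ and $(2+\mathrm i)^2=3+4\mathrm i$ give
$$
\gamma_5=(2,1,-2,-1)\,,\qquad\gamma_{25}=(3,4,-3,-4)\,.
$$
Up to sign, the nonzero columns of $gZ$ are $5g$, $4g$, $3g$, and those of $X_{1,x}$ are $5x$, $xK_1$, $2L_1$, $L_1$. If $x$ runs through representatives of the five cosets of $K_1$, the energies of the arrays $X_{1,x}$ add up to $2G$ modulo $25$. So $\mathcal L$ may consist of $13$ copies of each of these five arrays.
\end{ex}

\section{Solutions with entries $\pm1$}\label{Section: signs}

One more application of Proposition~\ref{Prop.regroup} assembles ternary columns into columns without zeros.

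\begin{thm}\label{Thm: main}
For a finite group $G$, the following statements are equivalent.
\begin{itemize}
\item[(i)] There is an abelian $2$-group $T$ for which a $(G\times T)$-invariant Hadamard matrix exists.
\item[(ii)] The odd part of $|G|$ is a square.
\end{itemize}
If they hold, one can take $T\cong\Z_E^a\times\Z_2^b$ for some $a$ and $b$, where $E\geq2$ is any power of two such that $E\nmid p+1$ for all odd primes $p$ dividing $|G|$.
\end{thm}

\begin{proof}
If (i) holds, the square of the row sum of the matrix equals $|G|\,|T|$. This gives (ii).

Assume (ii), and let $E$ be as in the statement; every sufficiently large power of two qualifies. Apply Proposition~\ref{Prop.Euclid} to the family of Proposition~\ref{Prop.uniform}. We obtain a family over some group $T_0=\Z_E^r$ whose nonzero columns are ternary. By~\eqref{uniform}, there is a power of two $N$ such that
\begin{itemize}
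\item every $g\in G$ lies in the support of exactly $N$ columns, and
\item at most $N$ columns have two or more nonzero entries.
\end{itemize}
By repeating the family we may assume that $N>|T_0|$.

We divide the columns into $N$ classes. First put the columns with two or more nonzero entries into different classes. Suppose that $\ell_g$ of these columns have $g$ in their support. Then exactly $N-\ell_g$ classes do not yet cover $g$, and the family has exactly $N-\ell_g$ columns equal to $\pm g$. Put one of them into each of these classes, and do this for every $g$. Distribute the zero columns arbitrarily.

In every class, the supports of the nonzero columns now partition $G$. Hence every signed sum of the columns of a class has all its coefficients equal to $\pm1$. Proposition~\ref{Prop.regroup} gives a perfect array over a group $\Z_E^a\times\Z_2^b$ in which every column is such a sum. This array generates the required matrix.
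\end{proof}

\begin{corol}\label{Coro.abelian}
Let $u$ be odd, and let $G$ be any abelian group of order $u^2$. For every sufficiently large $t$, there is an abelian group of order $4^{t+1}u^2$ with odd part $G$ that contains a difference set with parameters
$$
(4M^2,\,2M^2-M,\,M^2-M)\,,\qquad M=2^tu\,.
$$
\end{corol}

\begin{proof}
Theorem~\ref{Thm: main} gives a solution of~\eqref{Conditions} for some $G\times T$, and $|T|$ is a power of $4$ because $|G|\,|T|$ is a square. The Kronecker product with the circulant matrix generated by $(1,1,1,-1)$ gives a solution for $G\times T\times\Z_4$. This step can be repeated.
\end{proof}

\begin{corol}\label{Coro.factor}
For every finite group $G$ there is a finite abelian group $A$ such that $G\times A$ contains a Hadamard difference set.
\end{corol}

\begin{proof}
Apply Theorem~\ref{Thm: main} to $G\times\Z_{2|G|}$.
\end{proof}

For cyclic $G=\Z_s$, the matrix in Theorem~\ref{Thm: main} is an $s\times s$ circulant whose entries are commuting $T$-invariant blocks. Such Hadamard matrices exist exactly when the odd part of $s$ is a square. For example, there is a perfect binary array of size $25\times4\times\cdots\times4\times2\times\cdots\times2$. The associated difference sets have cyclic Sylow subgroups at the odd primes dividing $M$, so they do not satisfy the conclusion of Lander's conjecture~\cite{La}.

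The classical self-conjugacy argument of Turyn~\cite{Tu65} shows that the condition on $E$ in Theorem~\ref{Thm: main} is sharp for cyclic $p$-groups. We use Ma's lemma (see~\cite[Chapter~VI]{BJL}) in the following form. Let $\mathcal G$ be an abelian group with a cyclic Sylow $p$-subgroup, and let $K$ be its subgroup of order $p$. If all character values of $X\in\Z[\mathcal G]$ are divisible by $p$, then $X=pX_1+KX_2$ for some $X_1,X_2\in\Z[\mathcal G]$.

\begin{corol}\label{Coro.sharp}
Let $p$ be an odd prime, let $e\geq1$, and let $E\geq2$ be a power of two. A $(\Z_{p^e}\times T)$-invariant Hadamard matrix exists for some abelian group $T$ of exponent dividing $E$ if and only if $e$ is even and $p\not\equiv-1\pmod E$.
\end{corol}

\begin{proof}
By Theorem~\ref{Thm: main}, it remains to exclude the case where $e$ is even and $p\equiv-1\pmod E$. Suppose that $X\in\Z[\Z_{p^e}\times T]$ has coefficients $\pm1$ and satisfies $XX^*=n$. Its character values lie in the cyclotomic field of order $p^eE$. Since $p\equiv-1\pmod E$, complex conjugation fixes every prime ideal above $p$ in this field. As $p^2\mid n$, every character value of $X$ is divisible by $p$.

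Let $y$ be a group element of order $p$. Ma's lemma gives $(1-y)X\equiv0\pmod p$. The coefficients of $(1-y)X$ lie in $\{0,2,-2\}$, so $(1-y)X=0$. Multiplying by $X^*$ gives $n(1-y)=0$, a contradiction.
\end{proof}

\begin{rem}
All steps of the construction are effective, but each use of Proposition~\ref{Prop.regroup} increases the size of the auxiliary group exponentially. For $G=\Z_{u^2}$ with odd $u>1$, the theorem of~\cite{OAI} excludes $T=\Z_4$, while Theorem~\ref{Thm: main} provides some abelian $2$-group $T$. We do not know whether $|T|$ can be bounded by a fixed power of $u$, as the power of two can be in Seberry's theorem~\cite{Se}.
\end{rem}

\end{document}
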